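\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lt}{\mathfrak{t}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\GG}{\widehat{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
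\newcommand{\cS}{\mathcal{S}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\IH}{I\!H}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}

\begin{document}
\title{Coulomb Branches, Special Nilpotent Orbits, and Quantum Cohomology of Cotangent Bundles of Flag Varieties at $q=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equivariant intersection cohomology of the closure of every special nilpotent orbit is a commutative ring. After inverting the dilation parameter, it is a quotient of the Coulomb branch algebra with coadjoint matter.

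We then compute, for every flag variety $G/P$, the specialization at $q=1$ of the equivariant quantum cohomology of $T^*(G/P)$, modulo torsion in the dilation parameter. The answer is given by a Kazhdan--Lusztig cell representation. Consequences include:
\begin{enumerate}
\item An exact criterion for the McBreen--Proudfoot prediction that this specialization is intersection cohomology. It holds whenever the family of the Richardson orbit is a singleton, and it fails for odd quadrics.
\item Cyclicity of every special representation of a Weyl group under its Gaudin operators.
\end{enumerate}
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a simple, simply connected complex group, and let $\GG=G\times\C^\times_k$, where the second factor dilates $\g$. For a flag variety $\cP=G/P$, Chan, Chan, Chow and Lam \cite{CCCL} computed how the Iwahori--Coulomb branch of the coadjoint representation acts, through shift operators, on the equivariant quantum cohomology of $T^*\cP$. Their formula is a Laurent polynomial in the Novikov variables $q$. It can therefore be evaluated at $q=1$, although the quantum product itself has a pole there \cite{BMO,Su}.

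McBreen and Proudfoot \cite{MP} conjectured that, for any conical symplectic resolution, the part of quantum cohomology that survives at $q=1$ is the intersection cohomology of the singular cone. In particular, this intersection cohomology should be a ring. They proved the conjecture for hypertoric varieties, where the ring had been found in \cite{BP}. We determine what survives for every $T^*\cP$. We also construct the ring for every special nilpotent orbit, whether or not its closure has a symplectic resolution.

Let $\cA$ be the flavor-deformed Coulomb branch algebra of $(G,\g^*)$, with loop parameter $\hbar=0$. At $q=1$ it acts on $H^\bullet_{\GG}(T^*\cB)$, where $\cB=G/B$, and commutes with the Springer action of the Weyl group $W$. Hence it acts on $\IH^\bullet_{\GG}(\overline\OO)$ for every nilpotent orbit $\OO$.

\begin{maintheorem}\label{thmA}
Let $\OO\subset\g$ be a special nilpotent orbit, with Springer representation $\tau$. Then $\IH^\bullet_{\GG}(\overline\OO)$ has a unique structure of commutative graded $\C[k]$-algebra with unit $1$ such that
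\[
z\cdot\gamma=(z\cdot1)\,\gamma\qquad\text{for all }z\in\cA,\ \gamma\in\IH^\bullet_{\GG}(\overline\OO).
\]
The homomorphism $\cA\to\IH^\bullet_{\GG}(\overline\OO)$, $z\mapsto z\cdot 1$, is surjective after inverting $k$. Moreover,
\[
\IH^\bullet_{\GG}(\overline\OO)\simeq\C[\Omega_\tau][k],
\]
where $\Omega_\tau$ is the reduced support of the Verma module of $\tau$ in the Calogero--Moser space of $W$.
\end{maintheorem}

In type A the ring $\C[\Omega_\tau]$ is known: it is the coordinate ring of a Schubert cell \cite{MTV,Be}. Analogous rings for affine Schubert varieties appear in \cite{FFR,Ha}. The algebraic core of Theorem~\ref{thmA} is Proposition~\ref{cyclic}. It is closely related to the theorem of Bonnaf\'e and Rouquier on minimal $b$-invariants in Calogero--Moser families \cite{BR}, and to the comparison of these families with Lusztig's proposed by Gordon and Martino \cite{GoM}. Our proof uses Springer fibers instead, and is the same in all types.

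The second part of the paper concerns $X=T^*\cP$. Put $H=H^\bullet_{\GG}(X)$. Following \cite{MP}, let $\sQ$ be the $\C[q^{\pm}]$-subalgebra of quantum cohomology generated by $H$, let $\mm\subset\C[q^\pm]$ be the ideal of $q=1$, and set
\[
\sR=\sQ/\mm\sQ,\qquad \sR'=\sR/\Ann(k),\qquad \sR''=\sR\big/\textstyle\bigcup_j\Ann(k^j).
\]
Let $\psi:H\to\sR'$ be the natural map. The decomposition theorem for the moment map gives $H=\bigoplus_\sigma H_\sigma$, where $\sigma$ runs over the irreducible constituents of $\Ind_{W_P}^W\sgn$. Let $\OO_P$ be the Richardson orbit of $P$, and $\cF_P$ the Lusztig family of its Springer representation. Define
\[
K=\bigoplus_{\sigma\in\cF_P}H_\sigma .
\]
The part of $\Ind_{W_P}^W\sgn$ belonging to $\cF_P$ is the representation $J_P$ of the left cell containing the longest element of $W_P$. Thus $K$ has rank $\dim J_P$ over $H^\bullet_{\GG}(\mathrm{pt})$.

\begin{maintheorem}\label{thmB}
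For every parabolic subgroup $P$, the following hold.
\begin{enumerate}
\item The kernel of $\psi$ is $\bigoplus_{\sigma\notin\cF_P}H_\sigma$.
\item The map $\psi$ induces an isomorphism $K\simeq\sR''$. If $P$ is maximal, it already induces $K\simeq\sR'$.
\item The summand $\IH^\bullet_{\GG}(\overline\OO_P)\subseteq K$ is a subring, with the product of Theorem~\ref{thmA}.
\end{enumerate}
\end{maintheorem}

Here is an outline of the proof. Near $q=1$, an element of $\cA$ splits quantum cohomology into two factors, one of which has fiber $K$. The difficulty is to show that the product has no pole on this factor. The algebra $\cA$ alone does not give this, because it moves $1$ only within the summand $\IH^\bullet_{\GG}(\overline\OO_P)$. We use the Seidel operator $\sS$ of the inverse of the dilation action. We first prove that $(\sS(\gamma_1\star\gamma_2),\gamma_3)$ is a polynomial in $q$, by deforming the Seidel space to a family of twisted cotangent bundles. We then prove that $\sS$ is invertible on $K$, using the quantum connection. Dividing by $\sS$ gives the result.

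\subsubsection*{The McBreen--Proudfoot conjecture}
Let $X_0=\Spec\C[X]$. The conjecture in \cite[\S2.3]{MP} has two parts: $\psi$ is surjective, and its kernel is the canonical complement of $\IH^\bullet_{\GG}(X_0)$ in $H$. Theorem~\ref{thmB}(2) proves the first part modulo $k$-power torsion, and exactly for maximal $P$. The second part is decided as follows.

\begin{maincor}\label{corMP}
The kernel of $\psi$ is the complement of $\IH^\bullet_{\GG}(X_0)$ if and only if the Springer correspondence attaches every constituent of $J_P$ to the orbit $\OO_P$. In that case $\IH^\bullet_{\GG}(X_0)\simeq\sR''$. The condition holds whenever $\cF_P$ is a singleton. If the moment map is birational onto its image, the condition is equivalent to the irreducibility of $J_P$.
\end{maincor}

\begin{exmp}
Let $\cP$ be a quadric of dimension $2m-1$ with $m\ge2$, so that $W$ and $W_P$ have types $B_m$ and $B_{m-1}$. The representation $\Ind_{W_P}^W\sgn$ is the sum of $\sgn$ and two irreducibles of dimensions $m$ and $m-1$. These two lie in one family, and the first is special. The moment map is birational, since an element $x$ of Jordan type $(3,1^{2m-2})$ determines the isotropic line $\im(x^2)$. Hence $\sR'$ has rank $2m-1$, while $\IH^\bullet_{\GG}(X_0)$ has rank $m$. The conjecture is therefore false as stated.
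\end{exmp}

\subsubsection*{Gaudin operators}
For a regular element $a\in\lt$, consider the commuting elements
\[
G_y(a)=\sum_{\alpha>0}\frac{\alpha(y)}{\alpha(a)}\,s_\alpha\in\C[W],\qquad y\in\lt .
\]
The proof of Theorem~\ref{thmA} also gives the following statement, which for symmetric groups goes back to the work of Mukhin, Tarasov and Varchenko \cite{MTV}.

\begin{maincor}\label{corGaudin}
Every special representation of $W$ has a cyclic vector for the operators $G_y(a)$, for every regular $a$. If $a$ is real, their joint spectrum on it is simple.
\end{maincor}

\begin{rem}
We do not decide whether $\sR'=\sR''$ for nonmaximal $P$. We make no claim about nonspecial orbits, or about symplectic resolutions other than $T^*\cP$.
\end{rem}

\subsection*{Notation}
Cohomology has complex coefficients, and degree means half the cohomological degree. We fix $T\subset B\subseteq P$ and identify $\g^*$ with $\g$. We write $\lt$ for the Lie algebra of $T$, $S=\C[\lt]$, $\Lambda$ for the coroot lattice, and $\widetilde W=W\ltimes\Lambda$. The group $H_2(\cP;\Z)$ is the quotient of $\Lambda$ by the coroots of the Levi subgroup, and $\C[q^\pm]$ is its group algebra. As in \cite{MP}, $q^\beta$ denotes $(-1)^{\langle c_1(\cP),\beta\rangle}$ times the usual Novikov monomial.

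\section{Part I: Intersection cohomology of special nilpotent orbits}

\subsection{Springer representations and families}
Each irreducible representation $\sigma$ of $W$ is attached by the Springer correspondence to a local system on an orbit $\OO_\sigma$. We normalize the correspondence so that the trivial representation is attached to the regular orbit. Let $\cB_f$ be the Springer fiber of $f$, and put $d(\OO)=\dim\cB_f$ for $f\in\OO$. Let $b(\sigma)$ be the lowest degree in which $\sigma$ occurs in $S$. We use the following facts from \cite{BM}.
\begin{enumerate}
\item[(S1)] If $\sigma$ occurs in $H_\bullet(\cB_f)$, then $f\in\overline\OO_\sigma$. Also, $b(\sigma)\ge d(\OO_\sigma)$.
\item[(S2)] The Springer representation $\tau$ of $\OO$ is the part of $H_{2d(\OO)}(\cB_f)$ fixed by the centralizer of $f\in\OO$. It occurs exactly once in $S^{d(\OO)}$, and $\IH^{\bullet-2d(\OO)}_{\GG}(\overline\OO)=\Hom_W(\tau,H^\bullet_{\GG}(T^*\cB))$.
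\end{enumerate}

Let $\le$ be the two-sided Kazhdan--Lusztig preorder on irreducible representations, with $\sgn$ smallest. Its equivalence classes are the families, and each contains one special representation. Let $\omega(\sigma)$ be the scalar by which $\sum_{\alpha>0}s_\alpha$ acts on $\sigma$.
\begin{enumerate}
\item[(F1)] If $\sigma\le\sigma'$, then $\omega(\sigma)\le\omega(\sigma')$, with equality if and only if they lie in one family. Indeed, $\omega(\sigma)=a(\sigma\otimes\sgn)-a(\sigma)$, and both Lusztig's $a$-function and tensoring with $\sgn$ strictly reverse the order on families \cite{L1,Ge}.
\item[(F2)] If $\sigma_0$ is the special representation in the family of $\sigma$, then $\OO_\sigma\subseteq\overline\OO_{\sigma_0}$ (\cite[\S2]{GM}, \cite[\S5]{Ge}).
\item[(F3)] For special $\sigma$ and $\sigma'$, we have $\sigma\le\sigma'$ if and only if $\OO_\sigma\subseteq\overline\OO_{\sigma'}$ \cite[\S5]{Ge}.
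\item[(F4)] The Springer representation $\tau$ of $\OO_P$ is special and occurs once in $\Ind_{W_P}^W\sgn$. Every constituent $\sigma$ of this representation satisfies $\sigma\le\tau$ \cite{L1}.
\end{enumerate}

\subsection{Cherednik algebras}
Let $\cH$ be the trigonometric double affine Hecke algebra at $\hbar=0$. It is identified with the Iwahori--Coulomb branch algebra in \cite[\S3.1]{CCCL}, where a basis $A_x$, $x\in\widetilde W$, is constructed. We use the basis $T_x=(-1)^{\ell(x)}A_x$. Then $\cH=S[k]\otimes\C[\widetilde W]$, with
\[
T_{s_i}\xi-s_i(\xi)T_{s_i}=k\langle\xi,\alpha_i^\vee\rangle,\qquad \xi\in\lt^*,\quad 0\le i\le\dim\lt,
\]
where $\alpha_0^\vee=-\theta^\vee$ and $s_0=s_\theta t_{-\theta^\vee}$ for the highest root $\theta$. Put $X^\lambda=T_{t_\lambda}$, and let $\ee$ be the average of the $T_w$ over $W$. Let $\HH=S[k]\otimes\C[W]\subset\cH$ be the graded affine Hecke algebra.

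The rational Cherednik algebra $\bH$ is generated by $W$, commuting elements $x\in\lt^*$ of degree $1$, and commuting elements $y\in\lt$ of degree $-1$. The group $W$ conjugates these in the usual way, and
\[
[y,x]=\sum_{\alpha>0}\langle x,\alpha^\vee\rangle\langle\alpha,y\rangle s_\alpha .
\]
Let $Z$ be its center, so that $\Spec Z$ is the Calogero--Moser space. It contains the $W$-invariant polynomials in the $y$'s, and the Euler element
\[
\eu=\sum_ix_iy_i+\sum_{\alpha>0}s_\alpha ,
\]
where $x_i$ and $y_i$ are dual bases. For both algebras, the Satake isomorphism identifies the center with the spherical subalgebra \cite{EG,Et}. By \cite[\S3.5]{CCCL} we may therefore regard $\cA$ as the center of $\cH$, and
\begin{equation}\label{satake}
\ee\cH\ee=\cA\ee,\qquad \ee\bH\ee=Z\ee .
\end{equation}

For a representation $V$ of $W$, let $M(V)=S\otimes V$ be the Verma module of $\bH$, in which $\lt$ kills $V$. If $\sigma$ is irreducible, then $\eu$ acts on $M(\sigma)$ by $\omega(\sigma)$. Invariant polynomials in the $y$'s without constant term act by zero on $M(V)$. Hence so do all monomials in the $y$'s of sufficiently large degree.

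The next lemma is Cherednik's comparison of the two algebras \cite[\S2.12]{Ch}, in the form that we need.

\begin{lem}\label{compare}
Let $\varphi(u)=(1-e^{-u})^{-1}-u^{-1}\in\C[[u]]$. The formulas
\[
T_w\mapsto w,\qquad X^\lambda\mapsto e^{k\lambda},\qquad \xi\mapsto\xi+k\sum_{\alpha>0}\langle\xi,\alpha^\vee\rangle\,\varphi(k\alpha^\vee)\,s_\alpha
\]
make $M(V)[k]$ a graded $\cH$-module, isomorphic to $\cH\otimes_{\C[\widetilde W]}V$ with $\Lambda$ acting trivially on $V$. The images of $\cH[k^{-1}]$ and $\bH[k^{\pm1}]$ in $\End(M(V)[k^{\pm1}])$ coincide.
\end{lem}
\begin{proof}
The Dunkl embeddings of $\cH$ and $\bH$ send $\xi$ respectively to
\[
p_\xi+k\sum_{\alpha>0}\frac{\langle\xi,\alpha^\vee\rangle}{1-X^{-\alpha^\vee}}s_\alpha
\qquad\text{and}\qquad
p_\xi+\sum_{\alpha>0}\frac{\langle\xi,\alpha^\vee\rangle}{\alpha^\vee}s_\alpha ,
\]
where the $p_\xi$ are commuting momenta. Substituting $X^\lambda=e^{k\lambda}$ and subtracting shows that our formulas define a homomorphism $\cH\to\bH[[k]]$. All the series terminate on $M(V)$. The resulting map $\cH\otimes_{\C[\widetilde W]}V\to M(V)[k]$ is a map of graded free $\C[k]$-modules that is bijective modulo $k$, so it is bijective. Finally, $k\lambda=\log X^\lambda$ acts as a polynomial in $X^\lambda$. Thus the formulas can be inverted once $k$ is invertible.
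\end{proof}

\subsection{Verma modules of special representations}
Let $\OO$ be a special orbit with Springer representation $\tau$, and put $d=d(\OO)$. By (S2), the degree $d$ part of $\ee M(\tau)=(S\otimes\tau)^W$ is spanned by a single vector
\[
h=\sum_if_i\otimes u_i ,
\]
where the $u_i$ form a basis of $\tau$ and the $f_i$ form a basis of the copy of $\tau$ in $S^d$.

\begin{prop}\label{cyclic}
The vector $h$ generates $M(\tau)$ as an $\bH$-module. In particular, $\ee M(\tau)=Zh$.
\end{prop}
\begin{proof}
\emph{Step 1: a module that detects $h$.} Fix $f\in\OO$. Let $N$ be the equivariant homology of $\cB_f$ for the Jacobson--Morozov one-parameter subgroup of $\GG$ that fixes $f$. It is an $\HH$-module \cite[\S8]{L2}. It is free over $\C[k]$ with $N/kN=H_\bullet(\cB_f)$, because $\cB_f$ has no odd homology \cite{DLP}. On $N/kN$, the group $W$ acts by the Springer action, and $\lt^*$ acts by cap product, up to an overall sign. Lifting the inclusion $\tau\subseteq H_{2d}(\cB_f)$ gives an $\HH$-linear map
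\[
\Phi:M(\tau)[k]=\HH\otimes_{\C[W]}\tau\longrightarrow N .
\]
The pairing $S^d\times\tau\to H_0(\cB_f)$ is $W$-invariant. It is nonzero, since the $d$-th power of an ample class pairs positively with the sum of the components of $\cB_f$. By Schur's lemma it is perfect on the unique copy of $\tau$ in $S^d$, and it does not vanish on the invariant tensor $h$. Hence $\Phi(h)\ne0$.

\emph{Step 2: generators of the submodule.} Suppose that $U=\bH h$ is a proper submodule. It is graded, and $U_0=0$ because $\tau$ is irreducible. Choose a graded $W$-stable complement $\bigoplus_jV_j$ to $\lt^*U$ in $U$, where $V_j$ is irreducible of type $\sigma_j$ and degree $d_j\ge1$. On $U/\lt^*U$, the element $\eu$ acts both as $\sum_{\alpha>0}s_\alpha$ and as the scalar $\omega(\tau)$. Thus
\begin{equation}\label{sameomega}
\omega(\sigma_j)=\omega(\tau)\qquad\text{for all }j .
\end{equation}
By Lemma~\ref{compare}, $U[k]$ is an $\HH$-submodule of $M(\tau)[k]$. By the graded Nakayama lemma it is generated by the $V_j$. Therefore $h\in\sum_j\ee\HH V_j$. By Step 1, there is an index $j$ such that $\Phi$ is nonzero on the degree $d$ part of $\ee\HH V_j$. Write $\sigma=\sigma_j$.

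\emph{Step 3: the contradiction.} Since $\Phi(V_j)\ne0$, the representation $\sigma$ occurs in $H_\bullet(\cB_f)$, so $\OO\subseteq\overline\OO_\sigma$ by (S1). The space $\ee\HH V_j$ vanishes in degrees below $d_j+b(\sigma)$. Hence
\[
d(\OO_\sigma)\le b(\sigma)\le d-d_j<d ,
\]
and $\OO_\sigma\ne\OO$. Let $\sigma_0$ be the special representation in the family of $\sigma$. By (F2), $\OO$ lies in the boundary of $\OO_{\sigma_0}$. As $\tau$ is special, (F3) shows that its family is strictly below that of $\sigma$. Then $\omega(\tau)<\omega(\sigma)$ by (F1), which contradicts \eqref{sameomega}.

The last assertion follows from \eqref{satake}.
\end{proof}

\subsection{The Coulomb branch action at \texorpdfstring{$q=1$}{q=1}}\label{secaction}
Let $X=T^*\cP$ and $H=H^\bullet_{\GG}(X)$. Let $\Stab(u)$, $u\in W/W_P$, be the stable basis denoted by $\Stab^-(u)$ in \cite{CCCL}, and let $\cS_P$ be its span over $S[k][q^\pm]$. We use the following results of \cite[\S\S3.1, 3.2, 3.4]{CCCL}, specialized to $\hbar=0$ and written in our sign conventions.
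\begin{enumerate}
\item[(C1)] The algebra $\cH$ acts on $\cS_P$. The subring $S[k]$ acts through the equivariant parameters, and
\[
T_{wt_\lambda}\Stab(u)=\sgn(w)\,q^{u^{-1}(\lambda)}\Stab(wu).
\]
For $i\ge1$ we have $T_{s_i}=-s_i-\frac{k}{\alpha_i}(s_i-1)$, where $s_i$ is the usual action on localized torus-equivariant cohomology.
\item[(C2)] The pushforward $\pi_*$ along $\cB\to\cP$ sends $\Stab(u)$ to $\Stab(uW_P)$.
\item[(C3)] For $P=B$, the formula $w\bullet\Stab(u)=\sgn(w)\Stab(uw^{-1})$ defines a $W$-action that preserves $H=S[k]$. On $H$ it is given by the operators $s_i+\frac{k}{\alpha_i}(s_i-1)$.
\item[(C4)] The module $H\otimes\C(q)$ is closed under the quantum product.
\end{enumerate}
The operators in (C3) are those of the Springer action \cite{L2}.

An element of $\cA$ commutes with $S$. In the localized algebra $\C(\lt,k)\rtimes\widetilde W$ it is therefore a combination of translations. At $\hbar=0$ these act by quantum multiplication by Seidel elements \cite{MO,Ir}. Thus
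\begin{equation}\label{seidelmult}
z\cdot\gamma=(z\cdot1)\star\gamma\qquad(z\in\cA).
\end{equation}

\begin{lem}\label{identify}
Let $\Delta=\prod_{\alpha>0}(k+\alpha)$. Then $\ee\cS_P=\Delta\cdot H[q^\pm]$. In particular, $\cA$ preserves $H[q^\pm]$, and at $q=1$ there is an isomorphism of $\cA$-modules
\[
H\simeq\ee M\big(\Ind_{W_P}^W\sgn\big)[k].
\]
It matches $H_\sigma$ with the summand coming from the $\sigma$-isotypic component. For $P=B$ it preserves degrees and matches the Springer action with right multiplication on $\C[W]$.
\end{lem}
\begin{proof}
By (C1), a localized class $\gamma$ is fixed by $T_{s_i}$ if and only if $(k+\alpha_i)s_i\gamma=(k-\alpha_i)\gamma$. So $\gamma$ is fixed by $\ee$ if and only if $\gamma/\Delta$ is $W$-invariant.

First let $P=B$. The restriction of $\Stab(u)$ to the base point is $\pm\Delta$ if $u$ is the identity, and is zero otherwise. A $W$-invariant localized class lies in $H$ as soon as its restriction to the base point is polynomial. Hence $\ee\cS_B\subseteq\Delta H[q^\pm]$. The $S[k]$-span of the stable basis is a free $\HH$-module on one generator of degree $\dim\cB=\deg\Delta$. Since $\ee\HH$ and $H$ have the same Hilbert series, the inclusion is an equality. The equality for general $P$ follows by applying $\pi_*$, which is $\HH$-linear and is surjective both on stable bases and on $\GG$-equivariant cohomology.

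By (C1) and Lemma~\ref{compare}, the specialization of $\cS_P$ at $q=1$ is $M(\Ind_{W_P}^W\sgn)[k]$. For $P=B$, the remaining assertions follow from (C3), using the basis $\sgn(u)\Stab(u)$.

For general $P$, the map $\pi_*$ is induced by the correspondence $\cB\times_{\cP}T^*\cP$, which lies over $\g$. It therefore comes from a morphism between the two semisimple perverse sheaves on the nilpotent cone \cite{BM}, and it preserves the summands indexed by each $\sigma$. On the algebraic side, (C2) shows that $\pi_*$ is induced by a surjection $\C[W]\to\Ind_{W_P}^W\sgn$. This proves the assertion about $H_\sigma$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thmA} and Corollary~\ref{corGaudin}}

\begin{proof}[Proof of Corollary~\ref{corGaudin}]
Localize $\bH$ and $M(\tau)$ to the regular locus $\lt_{\mathrm{reg}}$. The localized algebra is generated by $\C[\lt_{\mathrm{reg}}]$, $W$, and the elements $G_y=y+\sum_{\alpha>0}\alpha(y)\alpha^{-1}s_\alpha$. We have
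\[
y(f\otimes u)=\sum_{\alpha>0}\alpha(y)\frac{f-s_\alpha f}{\alpha}\otimes s_\alpha u .
\]
So $G_y$ is $\C[\lt_{\mathrm{reg}}]$-linear and acts on the fiber over $a$ by $G_y(a)$. The group $W$ fixes $h$ and normalizes the span of the $G_y$. Proposition~\ref{cyclic} therefore shows that $h(a)\in\tau$ is a cyclic vector for the $G_y(a)$. If $a$ and $y$ are real, these operators are self-adjoint, so cyclicity implies that the joint spectrum is simple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By (S2) and Lemma~\ref{identify}, there is an isomorphism of $\cA$-modules
\[
\IH^\bullet_{\GG}(\overline\OO)\simeq\ee M(\tau)[k]
\]
that raises degrees by $d$ and sends $1$ to $h$. By Proposition~\ref{cyclic}, the right side is free of rank one over $(Z/I)[k]$, with generator $h$, where $I=\Ann M(\tau)$. This defines the ring structure. By Lemma~\ref{compare} and \eqref{satake}, the algebra $\cA$ acts through $(Z/I)[k]$, and $\cA[k^{-1}]$ surjects onto $(Z/I)[k^{\pm1}]$. Uniqueness follows from this surjectivity, since there is no $k$-torsion.

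It remains to see that $Z/I$ is reduced. An element of $Z$ acts on the fiber of $M(\tau)$ over a real regular point $a$ by an operator that commutes with the $G_y(a)$. This operator is diagonalizable by Corollary~\ref{corGaudin}. A nilpotent element of $Z/I$ thus vanishes on a Zariski dense set of fibers, and so it is zero.
\end{proof}

\section{Part II: Quantum cohomology of cotangent bundles at \texorpdfstring{$q=1$}{q=1}}
Fix $P$, and put $X=T^*\cP$ and $n=\dim\cP$. Let $\tau$ be the Springer representation of $\OO_P$, and let $F$ be the fraction field of $S^W[k]$. We have $H=H^\bullet_G(\cP)[k]$. All matrices are taken in a homogeneous $S^W$-basis of $H_G^\bullet(\cP)$, and $\partial_k$ acts on their entries. The Poincar\'e pairing $(\cdot,\cdot)$ of $X$ takes values in $F$ and is nondegenerate.

\subsection{A polynomial three-point function}
The Seidel space of the inverse of the dilation cocharacter is the total space $E_0$ of $\cO(1)\boxtimes T^*\cP$ over $\PP^1\times\cP$ (compare \cite[\S3.5]{CCCL}). Let $\varpi$ be the class of a fiber of $E_0\to\PP^1$. For $\gamma\in H$, let $\tilde\gamma$ be its pullback from $\cP$ to $E_0$, and put $\hat\gamma=\varpi\tilde\gamma$. Write $\langle\cdots\rangle_\beta$ for the $\GG$-equivariant genus zero invariants of $E_0$ in the section class $([\PP^1],\beta)$, multiplied by $(-1)^{\langle c_1(\cP),\beta\rangle}$. At $\hbar=0$, the shift operator is the operator $\sS$ defined by
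\[
(\sS\gamma_1,\gamma_2)=\sum_\beta q^\beta\langle\hat\gamma_1,\hat\gamma_2\rangle_\beta .
\]
It is quantum multiplication by $\sS(1)$. It is invertible over $F$, because shift operators define a group action \cite[\S2.3]{CCCL}.

\begin{prop}\label{poly}
For every $\gamma\in H$, the matrix of $\sS\circ(\gamma\star)$ has entries in $F[q^\pm]$.
\end{prop}

The proof combines the deformation to twisted cotangent bundles used in \cite{BMO} with an isotropy argument of the kind used for the global nilpotent cone \cite{Gi}.

Let $\mathfrak n$ be the nilradical of $\mathfrak p=\operatorname{Lie}P$, and $\mathfrak z$ the center of its Levi subalgebra. For $\zeta\in\mathfrak z$, the variety $X_\zeta=G\times_P(\zeta+\mathfrak n)$ is symplectic of dimension $2n$, with proper moment map $\mu:X_\zeta\to\g$. Dilation by $c$ maps $X_\zeta$ to $X_{c\zeta}$ and multiplies the symplectic form by $c$.

Put $\Xi=\mathfrak z\otimes H^0(\PP^1,\cO(1))$. For $\nu\in\Xi$, let $E_\nu$ be the subvariety of the bundle $\cO(1)\boxtimes(G\times_P(\mathfrak z\oplus\mathfrak n))$ on which the $\mathfrak z$-component equals $\nu$. The fiber of $E_\nu\to\PP^1$ over $t$ is $X_{\nu(t)}$, and the symplectic forms define a relative $2$-form with values in $\cO(1)$. The $E_\nu$ form a smooth $\GG$-equivariant family over $\Xi$ with central fiber $E_0$.

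A genus zero stable map to $E_\nu$ in a section class has one \emph{main component}, which is a section over $\PP^1$. Its image under $\mu$ is an element
\[
\phi\in\g\otimes H^0(\PP^1,\cO(1)).
\]
The other components lie in fibers of $E_\nu\to\PP^1$ and are contracted by $\mu$. Note that $\phi$ is determined by its values at any two points.

\begin{lem}\label{isotropic}
Fix $\nu$, a section class, and distinct points $t_1,t_2,t_3\in\PP^1$. Consider stable maps to $E_\nu$ in this class with three marked points lying over $t_1,t_2,t_3$. The image of the evaluation map in $\prod_iX_{\nu(t_i)}$ has dimension at most $3n$.
\end{lem}
\begin{proof}
Let $V$ be a smooth variety parametrizing such maps and dominating a component of the image. After shrinking $V$ and passing to an \'etale cover, we may assume that the dual graph is constant and that each component of the family of curves is $V\times\PP^1$. The main component gives a map $\sigma:V\times\PP^1\to E_\nu$. The relative $2$-form pulls back to an element of $\Omega^2(V)\otimes H^0(\PP^1,\cO(1))$. The values of a section of $\cO(1)$ at three distinct points satisfy a fixed linear relation with nonzero coefficients $c_i$. Hence
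\[
\sum_ic_i\,\sigma(\cdot,t_i)^*\omega_i=0 ,
\]
where $\omega_i$ is the symplectic form of $X_{\nu(t_i)}$.

The $i$-th marked point is joined to $\sigma(\cdot,t_i)$ by a chain of components mapping to $X_{\nu(t_i)}$. A regular $2$-form on $V\times\PP^1$ is pulled back from $V$, so it has the same restriction to every section. It follows that $\ev_i^*\omega_i=\sigma(\cdot,t_i)^*\omega_i$. The image of $V$ is thus isotropic for the symplectic form $\sum_ic_i\omega_i$.
\end{proof}

Let $\cM_\beta\to\Xi$ be the relative moduli stack of stable maps in the class $([\PP^1],\beta)$ with marked points over $0,1,\infty$. Let $\ev:\cM_\beta\to Y$ be the evaluation map to the family $Y\to\Xi$ with fibers $X_{\nu(0)}\times X_{\nu(1)}\times X_{\nu(\infty)}$. The stack $\cM_\beta$ is closed in
\[
\Xi\times\big(\g\otimes H^0(\cO(1))\big)\times\overline M_{0,3}\big(\PP^1\times\cP,([\PP^1],\beta)\big),
\]
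and $\ev$ determines $(\nu,\phi)$. Hence $\ev$ is proper.

\begin{lem}\label{small}
If $\langle c_1(\cP),\beta\rangle>n\dim\mathfrak p$, then $\dim\ev(\cM_\beta)<3n+\dim\Xi$.
\end{lem}
\begin{proof}
Call $\zeta\in\mathfrak z$ generic if $\ad\zeta$ has no common eigenvalue on $\mathfrak p$ and on $\g/\mathfrak p$. This is a nonempty open condition, and it implies that $\mu$ is injective on $X_\zeta$. By Lemma~\ref{isotropic}, each fiber of $\ev(\cM_\beta)\to\Xi$ has dimension at most $3n$. It suffices to improve this to $3n-1$ when $\nu(0)$, $\nu(1)$ and $\nu(\infty)$ are generic. For such $\nu$, the evaluation of a stable map is determined by $\phi$.

Let $f:\PP^1\to\cP$ be the projection of the main component, and let $\mathfrak p_f\subset\g\otimes\cO$ be the corresponding bundle of parabolic subalgebras. Let $\chi$ be the characteristic polynomial of $\ad\phi$ on $\mathfrak p_f$. The map $\chi(\ad\phi)$ kills $\mathfrak p_f$, so it induces a map
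\[
f^*T\cP=(\g\otimes\cO)/\mathfrak p_f\longrightarrow\g\otimes\cO(\dim\mathfrak p).
\]
This map is injective at $0$ by genericity. Therefore $\deg f^*T\cP\le n\dim\mathfrak p$.

By the hypothesis on $\beta$, the stable map must have a nonconstant component in the fiber over some point $t_0$. This is one of the finitely many points where $\nu$ is not generic. Fix $t_0$, and let $\Gamma$ be the set of all $\phi$ that arise in this way. Now apply Lemma~\ref{isotropic} to the points $0,\infty,t_0$. For each $\phi\in\Gamma$, the third marked point can move along the nonconstant component. This gives $\dim\Gamma+1\le3n$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{poly}]
Apply the WDVV equation on $E_0$, in section classes, to the insertions $\hat\gamma_1,\tilde\gamma_2,\varpi,\hat\gamma_3$. In each splitting, one side carries a class contained in a fiber over $\PP^1$. Invariants in such a class vanish if two insertions are divisible by $\varpi$, and they compute the quantum product of $X$ if one is. Comparing the groupings $(\hat\gamma_1,\tilde\gamma_2\mid\varpi,\hat\gamma_3)$ and $(\tilde\gamma_2,\varpi\mid\hat\gamma_1,\hat\gamma_3)$, and using the divisor equation for $\varpi$, we get
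\[
(\sS(\gamma_1\star\gamma_2),\gamma_3)=\sum_\beta q^\beta\langle\hat\gamma_1,\hat\gamma_2,\hat\gamma_3\rangle_\beta .
\]
It remains to show that this sum is finite.

The vertical tangent bundle of $E_\nu\to\PP^1$ has rank $2n$ and determinant $\cO(n)$. So the virtual class of $\cM_\beta$ has dimension $3n+\dim\Xi$. For $\beta$ as in Lemma~\ref{small}, its pushforward to the equivariant Chow group of $Y$ vanishes for dimension reasons. The Gysin restriction to $0\in\Xi$ commutes with proper pushforward, and it takes this virtual class to the one for $E_0$ \cite{BF}. Hence $\langle\hat\gamma_1,\hat\gamma_2,\hat\gamma_3\rangle_\beta=0$. Since $c_1(\cP)$ is ample, only finitely many effective classes remain.
\end{proof}

For $D\in H^2_G(\cP)$, let $\partial_D$ be the derivation $q^\beta\mapsto\langle D,\beta\rangle q^\beta$.

\begin{lem}\label{trace}
Let $C$ be an operator of quantum multiplication. Then, with a fixed sign,
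\[
\Tr(C\,\partial_D\sS)=\pm\Tr\big(C\,\sS\,\partial_k(D\star)\big).
\]
Here $C$ and $D$ may have coefficients in any field extension of $F(q)$, both sides being extended linearly.
\end{lem}
\begin{proof}
The full shift operator is the substitution $k\mapsto k\pm\hbar$ followed by a matrix $\sS+\hbar\sS_1+\cdots$. This matrix is regular at $\hbar=0$ in each Novikov degree, because the $\C_k^\times$-fixed loci of the moduli spaces are already proper. The shift operator commutes with the quantum connection \cite[\S8.2]{MO}, \cite[\S3]{Ir}. To first order in $\hbar$, this says
\[
\partial_D\sS=\pm[D\star,\sS_1]\pm\sS\,\partial_k(D\star).
\]
Multiply by $C=\gamma\star$ with $\gamma\in H$, and take the trace. The commutator contributes zero. By (C4) and Proposition~\ref{poly}, what remains is an identity in $F(q)$. It is linear in $C$ and in $D$.
\end{proof}

\subsection{The finite part of quantum cohomology}
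Let $L$ be the operator on $H$ that acts on $H_\sigma$ by $\omega(\sigma)-\omega(\tau)$. By (F1) and (F4),
\[
\ker L=K,\qquad \im L=\bigoplus_{\sigma\notin\cF_P}H_\sigma .
\]
Let $\Pi$ be the projection onto $K$ along $\im L$. It is a polynomial in $L$, and $\Pi(1)=1$.

Near $q=1$ we write $q^\lambda=e^{\langle v,\lambda\rangle}$ with $v\in(\lt^*)^{W_P}$. Let $D_v\in H^2_G(\cP)$ be the class whose restriction to the fixed point $uP$ is $u(v)$. It satisfies $\langle D_v,\lambda\rangle=\langle v,\lambda\rangle$.

\begin{lem}\label{euler}
There is an element $z\in\cA$ of degree $1$ whose action on $H[q^\pm]$ satisfies
\[
z\equiv kL\pmod\mm,\qquad z\equiv D_v\cup\pmod{(k)+\mm^2}.
\]
It has the form $z=D(q)\star+\,kc(q)$, where $D(q)\in H^2_G(\cP)[q^\pm]$ is congruent to $D_v$ modulo $\mm^2$, and $c\in\mm$.
\end{lem}
\begin{proof}
Let $\lambda_i$ be a basis of $\Lambda$ with dual basis $\xi_i$, and let $\ell$ be a Taylor polynomial of $\log$ at $1$ of large order. By Lemma~\ref{compare}, there is an element $a'\in\C[\widetilde W]$ such that
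\[
a=\sum_i\xi_i\,\ell(X^{\lambda_i})+ka'
\]
acts on every $M(V)[k]$ as $k(\eu-\omega(\tau))$. Define $z$ by $z\ee=\ee a\ee$. The first congruence follows from Lemma~\ref{identify}.

Modulo $k$, the class $\Stab(u)$ restricts to zero at every fixed point other than $uP$. By (C1), $X^\lambda$ then multiplies the restriction to $uP$ by $e^{\langle u(v),\lambda\rangle}$. So $a$ multiplies it by $u(v)$ modulo $\mm^2$. Since $D_v\cup$ commutes with $\ee$, this gives the second congruence.

The last assertion follows from \eqref{seidelmult}, because $z\cdot1$ has degree $1$ and $L(1)=0$.
\end{proof}

Put $A=S^W[k^{\pm1}]$, and let $\widehat A=A[[v]]$ be the completion of $A[q^\pm]$ at $q=1$. Put $\widehat H=H\otimes_{S^W[k]}\widehat A$. Choose a polynomial $p$ over $\C$ with $p(L)=\Pi$. Starting from $p(z/k)$, the iteration $x\mapsto3x^2-2x^3$ converges $\mm$-adically to an idempotent
\[
\varepsilon\in\widehat A[z]\subseteq\End(\widehat H),\qquad\varepsilon\equiv\Pi\pmod\mm .
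\]
It is quantum multiplication by $\varepsilon(1)\in\widehat H$. We call $\cK=\varepsilon\widehat H$ the \emph{finite part}.

\begin{lem}\label{unit}
The matrix $U=\sS\varepsilon+1-\varepsilon$ is invertible over $F[[v]]$.
\end{lem}
\begin{proof}
By Proposition~\ref{poly}, $g=\det U$ lies in $F[[v]]$. It is nonzero because $\det\sS\ne0$. Let $\delta=\partial_{D(q)}$. By Lemma~\ref{euler}, this is the Euler vector field in $v$ plus terms of higher order.

With respect to $\varepsilon$, the matrix $\sS$ is block diagonal and $\delta\varepsilon$ is block off-diagonal. Together with Lemma~\ref{trace}, this gives
\[
\frac{\delta g}{g}=\Tr(\varepsilon\sS^{-1}\delta\sS)=\pm\Tr\big(\varepsilon(\partial_kz-c)\big).
\]
The right side lies in $\widehat A$. Its value at $v=0$ is $\pm\Tr(\Pi(L+k\partial_kL)\Pi)$. Differentiating $L\Pi=0$ and multiplying on the left by $\Pi$ gives $\Pi(\partial_kL)\Pi=0$, so this value is zero. Thus $\delta g\in\mm g$. If the lowest term $g_r$ of $g$ has degree $r$ in $v$, comparing terms of degree $r$ gives $rg_r=0$. Hence $r=0$.
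\end{proof}

\begin{prop}\label{regular}
For every $\gamma\in H$, the matrix $\varepsilon\circ(\gamma\star)$ has entries in $\widehat A$. In particular, $\cK$ is closed under the quantum product.
\end{prop}
\begin{proof}
This matrix equals $U^{-1}\varepsilon\,\sS\circ(\gamma\star)$. By Proposition~\ref{poly} and Lemma~\ref{unit}, each of its entries $x$ lies in $F[[v]]$. By (C4), we have $fx\in A[[v]]$ for some nonzero $f\in\C[q^\pm]$. Let $\rho:F\to\C$ be any $\C$-linear functional that kills $A$, and apply it coefficientwise. Then $f\rho(x)=0$, so $\rho(x)=0$. Hence $x\in A[[v]]$.
\end{proof}

It remains to control the negative powers of $k$. Choose a real vector $v_0\in(\lt^*)^{W_P}$ that is injective as a function on $H_2(\cP;\Z)$. Its stabilizer in $W$ is $W_P$. The substitution $v=ksv_0$ embeds $\C(q)$ in the field of Laurent series in $ks$. Put $A_0=S^W[k][[s]]$.

\begin{lem}\label{integral}
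After this substitution, $\varepsilon$ has entries in $A_0$, and $\gamma\star$ has entries in $A_0[s^{-1}]$ for every $\gamma\in H$. Consequently, the value of $\varepsilon\circ(\gamma\star)$ at $v=0$ has entries in $S^W[k]$.
\end{lem}
\begin{proof}
By Lemma~\ref{euler}, the matrix $z'=z/k$ has entries in $A_0$, and $z'\equiv L+sD_{v_0}\cup$ modulo $k$. The assertion about $\varepsilon$ follows from its construction.

Let $r=|W/W_P|$, and let $\Theta\in A_0$ be the determinant of the vectors $1,z'(1),\dots,z'^{\,r-1}(1)$. Modulo $k$ it is a polynomial in $s$. The coefficient of $s^{r(r-1)/2}$ is the determinant of $1,D_{v_0},\dots,D_{v_0}^{r-1}$. This is nonzero, because $D_{v_0}$ has distinct restrictions to the fixed points. So $k$ does not divide $\Theta$.

By Cramer's rule, $\Theta\gamma=f(z')(1)$ for a polynomial $f$ over $A_0$. Hence $\Theta\,(\gamma\star)=f(z')$ has entries in $A_0$. By (C4), the entries of $\gamma\star$ lie in $A_0[(ks)^{-1}]$. Since $k$ is a prime element of $A_0$ that divides neither $\Theta$ nor $s$, they lie in $A_0[s^{-1}]$.

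Finally, by Proposition~\ref{regular}, the value of $\varepsilon\circ(\gamma\star)$ at $v=0$ is its constant term in $s$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thmB} and Corollary~\ref{corMP}}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $\widehat\sQ=\sQ\otimes_{S^W[k][q^\pm]}\widehat A$. By (C4) and flatness, this is the $\widehat A$-algebra generated by $H$ inside $\widehat H\otimes_{\C[q^\pm]}\C(q)$. We have $\widehat\sQ/\mm\widehat\sQ=\sR[k^{-1}]$.

The idempotent $\varepsilon(1)$ splits $\widehat\sQ$ into two factors. The factor $\varepsilon\widehat\sQ$ equals $\cK$ by Proposition~\ref{regular}. The unit of the other factor is $1-\varepsilon(1)\in\mm\widehat H$, so that factor vanishes modulo $\mm$. Therefore
\begin{equation}\label{localized}
\sR[k^{-1}]\simeq\cK/\mm\cK=K[k^{-1}],
\end{equation}
and the natural map from $H$ to this ring is $\Pi$. By Lemma~\ref{integral}, $K$ is a subring of $K[k^{-1}]$. Now $\sR''$ is the subring of $\sR[k^{-1}]$ generated by the image of $H$, so $\sR''=K$. This proves the first assertion of (2).

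For (1), the inclusion $\ker\psi\subseteq\im L$ follows from \eqref{localized}. Conversely, for $\gamma\in H$ we have
\[
kL\gamma\equiv z\cdot\gamma=(z\cdot1)\star\gamma\equiv0\pmod{\mm\sQ},
\]
because $z\cdot1\in\mm H[q^\pm]$. Hence $\psi(L\gamma)=0$.

For (3), the summand $H_\tau$ is $\IH^\bullet_{\GG}(\overline\OO_P)$ by (F4). By Lemma~\ref{identify} it is the $\cA$-module of Theorem~\ref{thmA}. Equation \eqref{seidelmult} shows that the product of $K$ satisfies $(a\cdot1)\gamma=a\cdot\gamma$ for $a\in\cA$. After multiplication by a power of $k$, every element of $H_\tau$ has the form $a\cdot1$. Thus the two products agree on $H_\tau$.

Finally, suppose that $P$ is maximal. In view of (1), we must show that $\psi$ is surjective. Write $v=\vartheta v_0$ and $D=D_{v_0}$, and localize $\sQ$ at $q=1$; this does not change $\sR$. By Lemma~\ref{euler}, $D\star$ equals $kL/\vartheta$ plus a matrix that is regular at $\vartheta=0$.

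Let $x\in\sQ$ have a pole of order $j\ge1$. By Lemma~\ref{integral}, its leading coefficient is $k^j\gamma$ with $\gamma\in H$. Since $\varepsilon x\in\cK$ has no pole, $\Pi\gamma=0$. So $\gamma=L^j\gamma'$ for some $\gamma'\in\im L$. The element $x-(D\star)^j\gamma'$ of $\sQ$ has a pole of smaller order. It has the same image in $\sR'$ as $x$, because $\psi(\gamma')=0$. By induction we may assume that $x$ has no pole. Its image is then $\psi(x|_{q=1})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corMP}]
The map $X_0\to\overline\OO_P$ is finite. Hence $\IH^\bullet_{\GG}(X_0)$ is the sum of the $H_\sigma$ with $\OO_\sigma=\OO_P$, and its canonical complement is the sum of the others.

Suppose that $\sigma$ is a constituent of $\Ind_{W_P}^W\sgn$ with $\OO_\sigma=\OO_P$. Then $\tau\le\sigma$ by (F2) and (F3), and $\sigma\le\tau$ by (F4). So $\sigma\in\cF_P$, and $\IH^\bullet_{\GG}(X_0)\subseteq K$. Each $H_\sigma$ is nonzero by Lemma~\ref{identify}. Equality therefore holds exactly when $\OO_\sigma=\OO_P$ for every constituent $\sigma$ of $J_P$. The first two assertions now follow from Theorem~\ref{thmB}.

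If $\cF_P$ is a singleton, then $J_P=\tau$ and the condition holds. If the moment map is birational, then $\tau$ is the only constituent attached to $\OO_P$, so the condition says that $J_P=\tau$.
\end{proof}

\end{document}
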